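\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}\newcommand{\fo}{\mathfrak o}
\newcommand{\fn}{\mathfrak n}\newcommand{\fu}{\mathfrak u}
\newcommand{\la}{\lambda}\newcommand{\ka}{\kappa}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\tR}{\widetilde R}\newcommand{\tM}{\widetilde M}
\newcommand{\git}{/\!\!/}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
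\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Plancherel density for hyperspherical dual pairs]
{Plancherel density for hyperspherical dual pairs:\\ beyond hook type and polarisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gan and Wang proved the numerical conjecture of Ben-Zvi, Sakellaridis and Venkatesh on the local Plancherel density for the hook-type models of even orthogonal groups. We prove it, for all split reductive groups, for every pair of hyperspherical varieties whose invariants match generically and in codimension one. Neither variety need be polarised or tempered. We verify the matching when one variety is polarised and the other is attached to it by the dual group and the colours. This gives the Plancherel density of the latter, which is the direction of the duality converse to Sakellaridis' formula.
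\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Relative Langlands duality \cite{BZSV} predicts that the Plancherel density of the basic vector in the quantization of a hyperspherical variety $M$ is an $L$-value attached to the dual variety $M^\vee$. Gan and Wang \cite{GW2} proved this for one family of generalised Whittaker models. In this paper we give a proof which applies to arbitrary split groups, nilpotent orbits and symplectic representations, and which uses no classification.

\subsection{Background}
A hyperspherical $G$-variety $M$ is the Whittaker induction of a symplectic representation $S$ of a reductive subgroup $H\subset G$, along a homomorphism $\iota:\SL_2\to G$ commuting with $H$. If $(e,h,f)$ is the corresponding triple, then
\[ M\cong G\times^H V_M,\qquad V_M=S\oplus(\h^\perp\cap\g^e). \]
Here $S$ has degree $1$, and a vector of $h$-weight $j$ in $\h^\perp\cap\g^e$ has degree $j+2$. We write $(H^\vee,\iota^\vee,S^\vee)$ for the data of a hyperspherical $G^\vee$-variety $M^\vee$, and $h^\vee$ for the neutral element of $\iota^\vee$. (The group $H^\vee$ is not the Langlands dual of $H$.) \emph{Throughout, $G$, $H$ and $H^\vee$ are connected.}

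One calls $M$ \emph{polarised} if $\iota$ is even and $S$ is the sum of two $H$-stable Lagrangians. It is then a twisted cotangent bundle of a spherical variety. In that case the Plancherel density was computed, under some hypotheses, by Sakellaridis \cite{Sa} and Sakellaridis--Wang \cite{SW}; see \cite[Proposition 9.2.1]{BZSV}, and \cite{WZ} for strongly tempered varieties. The dual of a polarised variety is usually not polarised, so these results cover only one direction of the duality. For non-polarised $M$, the results in the literature that we know of concern particular families, such as theta correspondences. Categorical statements for particular families are in \cite{CDMN,Me}, and conjectural duals for simple $G$ are tabulated in \cite{TWZ}.

\subsection{Results of \cite{GW2}}
The main theorem of \cite{GW2} concerns $\mathrm O_{2k}$ and the pair, found in \cite{GW1}, attached to the partitions
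\[ [2a-1,1^{2k-2a+1}]\qquad\text{and}\qquad[2k-2a-1,1^{2a+1}]. \]
Both varieties are polarised, and the proof transfers the Whittaker--Plancherel formula of a symplectic group by theta lifting.

\subsection{Main result}
Since \cite{BZSV} defines the dual only for polarised varieties, we must say which pairs we consider. Choose maximal tori $T_H\subset T$ of $H\subset G$, and put
\[ \Lambda=X_*(T_H)\subset X^*(T^\vee),\qquad \fa=\Lambda\otimes\C\subset(\g^\vee)^*,\qquad W=W_H,\qquad L=Z_G(T_H). \]
Let $A$ be the torus dual to $T_H$, and let $L_0=\ker(L^\vee\to A)$. The first condition is the usual relation between a variety, its dual group and its Arthur $\SL_2$.
\begin{itemize}
\item[(D1)] The homomorphism $\iota$ is principal in $L$. There is a graded identification $M^\vee\git G^\vee=\fa/W$, with $\fa$ in degree $2$, such that for general $\xi\in\fa$ the fibre over $W\xi$ is a single orbit, containing a point with moment $\xi$ and stabiliser $L_0$.
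\end{itemize}
These points form an $A$-torsor $\Sigma$ over an open subset $\fa^\circ\subset\fa$. For $\la\in\Lambda$, let $V(\la)$ be the irreducible $G^\vee$-module of extremal weight $\la$. Let $d(\la)$ be the least degree of a copy of $V(\la)$ in $\C[M^\vee]$ whose vector of weight $\la$ is non-zero on $\Sigma$. For a $T_H$-module $E$, put $|E|(\la)=\frac12\sum_\theta|\theta(\la)|$, summed over the weights of $E$ with multiplicity. The second condition is the one which involves $S$.
\begin{itemize}
\item[(D2)] One has $d=\Delta$, where $\Delta:=|V_M|-|\h|$.
\end{itemize}
This is a finite condition in codimension one. By Proposition \ref{walls}, $d=\sum_Zm_Z|\theta_Z|$ over finitely many hyperplanes $Z=\ker\theta_Z$, and the integer $m_Z$ depends only on $M^\vee$ over the generic point of $Z$.

\begin{thm}\label{main}
Suppose that $(M,M^\vee)$ satisfies {\rm(D1)} and {\rm(D2)}. Let $F$ be a non-Archimedean local field, with residue field of order $q$, over which $M$ is split and unramified in the sense of Section \ref{case}. Then the Plancherel density of the basic vector of $M$ is the pushforward, under $t\mapsto t\,q^{-h^\vee/2}$, of the measure
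\[ \frac{dt}{\det\big(1-(t,q^{-1/2})\,|\,V_{M^\vee}\big)}, \]
where $dt$ is the Haar probability measure on the compact form $H^\vee_c$ of $H^\vee$.
\end{thm}

By the Weyl integration formula, this is the density of \cite[Proposition 9.2.1]{BZSV}.

Our second result verifies the two conditions when $M^\vee$ is polarised, so that it is a twisted cotangent bundle of a spherical $G^\vee$-variety $X$. Suppose that $H\times\SL_2\to G$ is the dual group of $X$ \cite{SV,KS}; the properties we use are listed in Section \ref{pol}. Let $\cC_X\subset\Lambda\otimes\mathbb R$ be the cone spanned by the highest weights of $\C[X]$. Its facets are cut out by the valuations of colours and of $G^\vee$-stable divisors. Take $h^\vee$ dominant. For a rational hyperplane $Z\subset\fa$, let $\theta_Z$ be a primitive integral equation of $Z$, and let $V_Z$ be the sum of the weight spaces of $V_M$ whose weights vanish on $Z$. We say that \emph{$V_M$ is given by the colours of $X$} if $|V_Z|=0$ unless $Z$ is $W$-conjugate to the span of a facet of $\cC_X$, and if for $Z$ spanned by a facet
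\begin{equation}\label{colours}
|V_Z|=\begin{cases}\big(1-\tfrac12\langle h^\vee,\alpha^\vee\rangle\big)|\alpha| &\text{if $Z=\ker\alpha$ for a root $\alpha$ of $H$ with $\alpha\ge0$ on $\cC_X$,}\\ |\theta_Z|&\text{otherwise.}\end{cases}
\end{equation}
This expresses the rule of \cite[Section 7]{Sa} and \cite[Section 9.3]{BZSV} that the non-zero weights are the $W$-translates of the colours. The term in $h^\vee$ discards the colours which carry the Whittaker twist.

\begin{thm}\label{main2}
Let $M^\vee$ be any polarised hyperspherical variety. If $H\times\SL_2\to G$ is the dual group of $X$ and $V_M$ is given by the colours of $X$, then {\rm(D1)} and {\rm(D2)} hold. Hence the Plancherel density of $M$ is given by $M^\vee$.
\end{thm}

The main theorem of \cite{GW2}, in both directions, is a special case. In Section \ref{examples} we also treat the Fourier--Jacobi models of the minimal orbit in types $D_n$, $E_6$, $E_7$ and $E_8$. These are neither polarised nor tempered, and their Plancherel densities live on $G_2$.

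We should say what is not proved. We do not construct a partner for each hyperspherical variety, and we do not show that (D1) and (D2) are symmetric in $M$ and $M^\vee$. In \cite{BZSV} the representation $S$ is defined by its highest weights, and the description of all weights by colours is expected but not known in general. Like \cite[Assumption 1.11]{Bo}, we take the latter description as the definition.

\subsection{Method of proof}
We expand both sides as sums over $\Lambda/W$ of characters of line bundles on cotangent bundles of partial flag varieties of $G^\vee$. On the $p$-adic side the sum comes from the Cartan decomposition of $H$. Its shape is that of the monopole formula \cite{CHZ}, with the Hall--Littlewood factors proposed in \cite{CHMZ}, and our computation uses compact open subgroups in the style of \cite{MW}.

The main new point is that the coordinate ring of $M^\vee$ has the same expansion. We filter it by the eigenvalues of the Hamiltonian flows of its invariants. The model for this is the filtration of a Coulomb branch in \cite{BFN}, but no affine Grassmannian is available here, and the graded pieces must be found from the symplectic geometry of $M^\vee$. We use Knop's cross-sections \cite{Kn1}, and the local models in Lemma \ref{local}(b) are forms of his group scheme \cite{Kn2}. The idea that the dual symplectic representation is visible on a divisor in $\fa/W$ is due to Hameister, Luo and Morrissey \cite{HLM}, who conjecture this for tempered spherical varieties.

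\section{Preliminaries}

\subsection{The case under consideration}\label{case}
Let $F$ have characteristic $0$ and odd residual characteristic, with ring of integers $\fo$ and uniformiser $\varpi$. Let $\psi$ be a character of $F$ of conductor $\fo$. We assume that $H\subset G$ are split over $\fo$ and that $S$ is a symplectic representation over $\fo$. As $\iota$ is principal in $L$, we take $h$ to be the sum of the positive coroots of $L$. It gives a grading $\g=\bigoplus\g_j$ and subgroups $G_{\le0}$ and $U=G_{\ge1}\supset U_{\ge2}$. The nilpotent element is an $H$-invariant linear form $\gamma$ on $\g_2(\fo)$, extended by zero to $\g$. We assume that
\begin{equation}\label{inj} X\mapsto\mathrm{ad}^*(X)\gamma\quad\text{is injective on }\fu(\fo/\varpi). \end{equation}
Let $\chi$ be the character of $U^\flat=U(\fo)U_{\ge2}(F)$ which is trivial on $U(\fo)$ and equals $\psi\circ\gamma$ on $U_{\ge2}$.

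Let $\omega$ be the Schr\"odinger representation attached to a $T_H$-stable polarisation of $S\oplus\g_1$ over $\fo$, and let $\Phi_0$ be the characteristic function of the integral points. The group $U$ acts on $\omega$, and $U^\flat$ acts on $\Phi_0$ by $\chi$. We use the absence of anomaly in the following form: the projective Weil representation of $H(F)$ lifts to a unitary representation in which $H(\fo)$ fixes $\Phi_0$ and $T_H(F)$ acts by normalised dilations. This is automatic if $S\oplus\g_1$ has an $H$-stable polarisation. When all of the above holds, we call $M$ \emph{split and unramified} over $F$.

\subsection{Notation}
For $\la\in\Lambda$, let $p_\la(v)$ be the Hilbert series of $\C[\fa]^{W_\la}$. A general $\nu\in\Lambda\otimes\mathbb R$ near $\la$ defines a parabolic $P=LN$ for which $\la$ is dominant. Let $\bar P=L\bar N$ be its opposite. Let $\cL_\la$ be the line bundle on $G^\vee/\bar P^\vee$ with sections $V(\la)$, and put
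\[ E_\la=\Gamma\big(T^*(G^\vee/\bar P^\vee),\cL_\la\big), \]
with $V(\la)$ in degree $0$ and the fibres in degree $2$. The higher cohomology vanishes by Grauert--Riemenschneider, so
\begin{equation}\label{HL}
\ch E_\la(t,v)=\sum_{w\in W_G/W_L}w\Big(t^\la\prod_{\alpha\in\Phi(N)}\frac1{(1-t^{-\alpha^\vee})(1-v^2t^{\alpha^\vee})}\Big).
\end{equation}
In sums over $\Lambda/W$, the representatives and the parabolics may be chosen arbitrarily. We fix a rational $W_G$-invariant inner product $(\ ,\ )$ on $X_*(T)$.

\subsection{Measures}
The quantization of $M$ is the unitary induction of $\omega$ from $HU$ to $G$. Its basic vector $\phi_0$ is invariant under $K=G(\fo)$, is supported on $HUK$, and has value $\Phi_0$ at $1$. As in \cite{BZSV,GW2}, we divide the Tamagawa measure on $HU\backslash G$ by the Tamagawa volume of $K$, so that $\|\phi_0\|^2=p_0(q^{-1/2})$. In all other integrals, the integral points of a group have volume $1$. The Plancherel density is the measure on $T^\vee/W_G$ against which the Satake transform $\hat\varphi$ integrates to $\langle\varphi\cdot\phi_0,\phi_0\rangle$, for all $\varphi\in C_c(K\backslash G/K)$.

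\section{Plancherel density of basic function}

The next two sections prove the following two expansions.

\begin{prop}\label{padic}
If $\iota$ is principal in $L$, then
\[ \langle\varphi\cdot\phi_0,\phi_0\rangle=\sum_{\la\in\Lambda/W}q^{-\Delta(\la)/2}\,p_\la(q^{-1/2})\int_{G^\vee_c}\hat\varphi(t^{-1})\ch E_\la(t,q^{-1/2})\,dt. \]
\end{prop}

\begin{thm}\label{spectral}
If {\rm(D1)} holds, then the graded $G^\vee$-character of $\C[M^\vee]$ is
\[ \sum_{\la\in\Lambda/W}v^{d(\la)}\,p_\la(v)\ch E_\la(t,v). \]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\hat\varphi$ be the character of a representation $E$. By (D2) and the two expansions, $\langle\varphi\cdot\phi_0,\phi_0\rangle$ is the value at $v=q^{-1/2}$ of the Hilbert series of
\[ \mathrm{Hom}_{G^\vee}(E,\C[M^\vee])=(\C[V_{M^\vee}]\otimes E^*)^{H^\vee}, \]
where on the right $E$ is graded by $h^\vee$. Molien's formula turns this into the stated integral. Signs are immaterial, since each graded piece of $V_{M^\vee}$ is self-dual and $h^\vee$ is conjugate to $-h^\vee$ in the centraliser of $H^\vee$.
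\end{proof}

\begin{rem}
Suppose that (D1) holds and that each $W_G$-orbit meets $\Lambda$ in at most one $W$-orbit. Then $V(\la)$ occurs once in $E_\la$, and in no other summand $E_\ka$ with $|\ka|\ge|\la|$. Induction on $|\la|$ shows that (D2) is then also necessary for the conclusion of Theorem \ref{main}.
\end{rem}

\section{Inner product}

In this section we prove Proposition \ref{padic}. Fix $\la$ and $P$, and put $a=\varpi^\la$. This element is central in $L$ and contracts $N$.

\subsection{Stabilisation}
For real $m\ge1$, let $G_{m,r}$ and $G_{m,r+}$ be the Moy--Prasad groups at the point where a root element of valuation $n$ and degree $j$ has depth $n+mj/2$. Put
\[ U_m=U^\flat\cap G_{m,0},\qquad J_m=U_m\,G_{m,(m-1)+}. \]
The $U_m$ exhaust $U^\flat$, and $\chi$ extends to a character of $J_m$ trivial on $G_{m,(m-1)+}$. For a closed subgroup $C\subset J_m$, let $e_C$ be the projection onto the $\chi$-eigenspace of $C$. On contragredients we use $\chi^{-1}$ in place of $\chi$.

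\begin{lem}\label{stab}
Let $\pi$ be a smooth representation, and let $x\in\pi$, $x'\in\tilde\pi$ be fixed by $e_{J_1}$. Then $\vol(U_m)\langle a\,e_{U_m}x,e_{U_m}x'\rangle$ does not depend on $m\ge1$.
\end{lem}

\begin{proof}
We have $J_m=U_m(G_{\le0}\cap G_{m,(m-1)+})$, and the second factor lies in $G_{1,0+}$. Hence $e_{U_m}x=e_{J_m}x$. It suffices to compare $m>1$ with a slightly smaller $m'$. Then $U_{m'}=U^\flat\cap G_{m,0+}$, and $J_{m'}$ contains $C=G_{m,m-1}$. The character of $J_{m'}$ restricts on $C$ to the character of $C/G_{m,(m-1)+}$ defined by $\gamma$, which we call $\bar\gamma$. By \eqref{inj}, applied to the term of lowest degree, the stabiliser of $\bar\gamma$ in $U_m$ is $U_{m'}$.

Put $y=e_{U_{m'}}x$ and $y'=e_{U_{m'}}x'$. Factor $U_m$ along $N$, $L$, $\bar N$ and move the factors past $a$. This gives
\[ \langle a\,e_{U_m}y,e_{U_m}y'\rangle=\langle a\,e_{U_m\cap\bar N}\,y,\ e_{U_m\cap P}\,y'\rangle. \]
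The right side is the average of $[U_m:U_{m'}]$ terms $\chi(u^{-1}u')\langle auy,u'y'\rangle$, with $u\in U_m\cap\bar N$ and $u'\in U_m\cap P$ taken modulo $U_{m'}$. If such a term is non-zero, then $(u\bar\gamma)(k)=(u'\bar\gamma)(aka^{-1})$ for all $k\in C\cap a^{-1}Ca$.

Take $k\in C\cap N$. Since $u'\bar\gamma$ is trivial on $C\cap N$, so is $u\bar\gamma$. As $u\in\bar N$, the characters $u\bar\gamma$ and $\bar\gamma$ also agree on $C\cap\bar P$. So $u\bar\gamma=\bar\gamma$, and $u\in U_{m'}$. Taking $aka^{-1}\in C\cap\bar P$ then gives $u'\bar\gamma=\bar\gamma$ and $u'\in U_{m'}$. Only the term $\langle ay,y'\rangle$ survives, as required.
\end{proof}

\subsection{Passage to the Jacquet module}
Let $\pi$ be the unramified principal series with regular unitary parameter $t$. Let $\Omega_t(g)=\langle gx_0,x_0'\rangle$ be its spherical function, and put $x=e_{U_1}x_0$ and $x'=e_{U_1}x_0'$. Since $G_{\le0}\cap G_{1,0}\subset K$, these vectors are fixed by $e_{J_1}$. Below, $c$ denotes constants independent of $t$, of $\varphi$ and of the $P$-dominant element $\la$.

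\begin{lem}\label{jacquet}
We have
\[ \langle ax,x'\rangle=c\,\delta_P^{1/2}(a)\,\ch E_\la(t,q^{-1/2})\prod_{\alpha\in\Phi(G)}(1-q^{-1}t^{\alpha^\vee}). \]
\end{lem}

\begin{proof}
Let $\langle\ ,\ \rangle_N$ be Casselman's pairing of $\pi_N$ with $\tilde\pi_{\bar N}$ \cite[Section 4]{Ca}. We first show that $\langle ax,x'\rangle=\langle ax,x'\rangle_N$. The group $J=(N\cap G_{1,0})G_{1,0+}$ is the pro-unipotent radical of a parahoric with quotient $L(\fo/\varpi)$. The surjection $\pi^J\to\pi_N^{J\cap L}$ is bijective, since both sides have dimension $|W_G/W_L|$ times the number of points of the finite flag variety of $L$. So all $J$-fixed vectors are canonical lifts, and the two pairings agree on them.

The vector $x^+=e_{U_1\cap P}\,e_{G_{1,0+}}x_0'$ is $J$-fixed, because $e_{G_{1,0+}}x_0'$ is fixed by $G_{\le0}\cap G_{1,0}$. Moreover $x'=e_{U_1\cap\bar N}x^+$. The vector $ax$ is fixed by $U_1\cap\bar N$ and by $J\cap\bar P$. Therefore
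\[ \langle ax,x'\rangle=\langle ax,x^+\rangle=\langle ax,x^+\rangle_N=\langle ax,x'\rangle_N, \]
where for the middle equality one averages $ax$ over $J\cap N$.

By Lemma \ref{stab} for $L$, with $a=1$, the last pairing is a constant times the stable integral of $\chi(u)^{-1}\langle uax,x'\rangle_N$ over $U\cap L$. This depends only on the image of $x$ in the $\chi$-coinvariants of the maximal unipotent subgroup $N_0=(U\cap L)N$. That image is the average of the $yx_0$ over $y\in U_1\cap\bar N$.

We claim that $yx_0$ has image zero if $y\notin K$. Write $y\in N_0\varpi^\ka K$; then $\ka\neq0$. The element $y$ lies in the maximal unipotent subgroup $(N_0\cap Z_G(h))U$. By the usual rank one reduction, $\ka$ is a non-negative combination of the coroots of those roots of $N_0$ which do not occur in that subgroup. These have negative degree, so $(h,\ka)<0$. Hence $\langle\beta,\ka\rangle<0$ for some simple root $\beta$ of $L$. Then $\varpi^\ka x_0$ is fixed by a subgroup of $N_0$ on which $\chi$ is non-trivial, and the claim follows. The same argument applies to $x'$. So, up to a constant, we may replace $x,x'$ by $x_0,x_0'$ in the stable integral.

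By Macdonald's formula \cite{Ma}, for $l\in L$,
\[ \langle lx_0,x_0'\rangle_N=c\,\delta_P^{1/2}(l)\sum_{w\in W_G/W_L}w\Big(\Omega^L_t(l)\prod_{\alpha\in\Phi(N)}\frac{1-q^{-1}t^{-\alpha^\vee}}{1-t^{-\alpha^\vee}}\Big). \]
The stable integral of $\chi^{-1}\Omega^L_t$ over $U\cap L$ is $c\prod_{\alpha\in\Phi(L)}(1-q^{-1}t^{\alpha^\vee})$ \cite[Proposition 2.14]{LM}. Now compare with \eqref{HL}.
\end{proof}

\subsection{Proof of Proposition \ref{padic}}
The double coset $H(\fo)aH(\fo)$ has volume $q^{|\h|(\la)}p_\la(q^{-1/2})/p_0(q^{-1/2})$. So the Cartan decomposition of $H$ gives
\[ \langle\varphi\cdot\phi_0,\phi_0\rangle=\sum_{\la\in\Lambda/W}q^{|\h|(\la)}p_\la(q^{-1/2})\,I_\la,\qquad I_\la=\int_U\varphi(ua)\langle\omega(ua)\Phi_0,\Phi_0\rangle\,du. \]
At $u=1$ the matrix coefficient equals $q^{-|S\oplus\g_1|(\la)/2}$. Since the lattice $\g_1(\fo)$ is self-dual, it is supported on a single coset of $U^\flat\cdot aU^\flat a^{-1}$, hence on this group. As $\fu$ is a self-dual $H$-module, $\vol(U_m\,aU_ma^{-1})=q^{|\fu|(\la)}\vol(U_m)$. Thus, with probability measures on $U_m$,
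\[ I_\la=q^{|\fu|(\la)-|S\oplus\g_1|(\la)/2}\lim_{m\to\infty}\vol(U_m)\iint_{U_m\times U_m}\varphi(uau')\chi(uu')\,du\,du'. \]
Insert the spherical inversion formula
\[ \varphi(g)=c\int_{G_c^\vee}\hat\varphi(t^{-1})\,\Omega_t(g)\prod_{\alpha\in\Phi(G)}(1-q^{-1}t^{\alpha^\vee})^{-1}dt, \]
and apply Lemmas \ref{stab} and \ref{jacquet} to $\chi^{-1}$. We have $\delta_P(a)=q^{-|\g_0|(\la)-2|\fu|(\la)}$, and $\g_0\oplus\g_1\cong\g^e$ as $H$-modules. Therefore
\[ I_\la=c\,q^{-|S\oplus\g^e|(\la)/2}\int_{G_c^\vee}\hat\varphi(t^{-1})\ch E_\la(t,q^{-1/2})\,dt. \]
Taking $\la=0$ and $\varphi=1_K$ shows that $c=1$. Since $|S\oplus\g^e|-2|\h|=\Delta$, we are done. \qed

\section{Functions on the dual variety}\label{dual}

We now prove Theorem \ref{spectral}. Here and in Section \ref{wallsec} only the dual side occurs, so \emph{we drop the superscript $\vee$} from $G,H,L,P,N,M,S,\iota$. We identify $\g$ with $\g^*$ and write $\mu$ for the moment map.

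\subsection{Set-up}
Put $r=\dim\fa$, so that $\dim M=2\dim N+2r$. A \emph{mirror} is a reflecting hyperplane of $W$. Shrink $\fa^\circ$ to the complement of a $W$-stable conical hypersurface which contains the mirrors and the root hyperplanes of $G$ in $\fa$. The components of this hypersurface are called \emph{walls}.

\begin{lem}\label{fibres}
Each component of each fibre of $M\to\fa/W$ has dimension $2\dim N+r$ and dominates an adjoint orbit of dimension $2\dim N$.
\end{lem}

Equidimensionality is a theorem of Losev \cite{Lo}; see \cite{FGT} for related isotropy statements.

\begin{proof}
Let $\mathcal F$ be a fibre and $x_0$ a point of its closed orbit. By the Hilbert--Mumford criterion, $\mathcal F$ is a countable union of sets $G\mathcal F_\beta$, where $\mathcal F_\beta$ is the set attracted to $x_0$ by a cocharacter $\beta$ of $G_{x_0}$. Each $\mathcal F_\beta$ is isotropic. Its moment image lies in a coset $\mu(x_0)+[\mathfrak b,\mathfrak b]$ of a Borel subalgebra $\mathfrak b$, and such a coset meets every adjoint orbit $\mathbb O$ in an isotropic subvariety \cite[Theorem 3.3.7]{CG}. So the graph of $\mu$ over $\mathcal F_\beta\cap\mu^{-1}(\mathbb O)$ is isotropic in $M\times\mathbb O^-$. It lies in the zero level of the moment map, so its $G$-saturation is isotropic too. Hence
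\[ \dim(\mathcal F\cap\mu^{-1}(\mathbb O))\le\dim N+r+\tfrac12\dim\mathbb O. \]
Only finitely many $\mathbb O$ occur. They lie in $\overline{G\fa}$, so have dimension at most $2\dim N$. Since every component of $\mathcal F$ has dimension at least $2\dim N+r$, the lemma follows.
\end{proof}

Let $R=\C[M]$. Let $\tM=\Spec\tR$ be the normalisation of $M\times_{\fa/W}\fa$, so that $R=\tR^W$. Over $\fa^\circ$ it equals $G\times^L\Sigma\cong G/L_0\times\fa^\circ$. The action of $A$ on $\Sigma$ grades the ring of this open subset by $\Lambda$, and we write $f=\sum f_\la$. The \emph{support} of $f$ is the set of $\la$ with $f_\la\ne0$. With a suitable sign convention,
\begin{equation}\label{flow} X_p f_\la:=\{p,f_\la\}=(\partial_\la p)f_\la\qquad(p\in\C[\fa]). \end{equation}
In particular $W$ permutes the components, and elements of $R$ have $W$-stable support.

For a parabolic $P=LN$ put $Y_P=G\times^{\bar P}(\fa+\bar\fn)$. Let $Y$ be its affinisation. It is the normalisation of the image of $Y_P$ in $\g\times\fa$, so it is independent of $P$. The map $Y_P\to Y$ is projective and birational. It contracts no divisor, because it is an isomorphism over $\fa^\circ$ and is generically finite on every fibre over $\fa$. The canonical bundle of $Y_P$ is trivial. By Grauert--Riemenschneider, $Y$ has rational singularities and so is Cohen--Macaulay, and $H^{>0}(Y_P,\cL_\la)=0$ for $P$-dominant $\la$. For such $\la$, the $\C[\fa]$-module $\Gamma(Y_P,\cL_\la)$ is therefore free, with fibre $E_\la$ at $0$.

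There is a morphism $\tM\to Y$. Over each wall lies a single, reduced, prime divisor of $Y$. By Lemma \ref{fibres}, every prime divisor of $\tM$ outside $G\times^L\Sigma$ dominates one of these.

\subsection{Codimension one}
Fix a wall $Z$ with equation $\pi$. Let $\cO$ be the local ring of $\fa$ along $Z$. Let $\cD$ be the local ring of $Y$ along the divisor over $Z$, and $\cK$ its fraction field. Then $\tR\otimes_{\C[Y]}\cK$ is a group algebra $\cK[\Lambda]$, with a multiplicative basis $y^\la$ of weight vectors. The subring $\tR_Z=\tR\otimes_{\C[Y]}\cD$ consists of the elements regular along all prime divisors $D$ of $\tM$ over $Z$.

\begin{lem}\label{local}
For a suitable basis $y^\la$, the following hold.
\begin{itemize}
\item[(a)] If $Z$ is not a mirror, then $\tR_Z=\bigoplus_\la\pi^{n_Z(\la)}\cD y^\la$. Either $n_Z$ is linear, or $Z$ is a rational hyperplane and $n_Z$ is linear on each closed side of it.
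\item[(b)] Let $Z$ be the mirror of $s$, and let $\delta$ generate $\{\la:s\la=-\la\}$. Then $\tR_Z$ is graded by $\Lambda/\Z\delta$, and $s$ acts trivially on $\tR_Z/\pi$. There is a monic polynomial $\phi$ over $\cD$, of degree $k\in\{1,2\}$ with $(1-s)\Lambda\subset k\Z\delta$, with the following property. Put $u=\phi(y^\delta)/\pi$. For each $\ka$, the part of $\tR_Z$ supported on $\ka+\Z_{\ge0}\delta$ has the $\cD$-basis
\[ y^{\ka+i\delta}u^j\qquad(0\le i<k,\ j\ge0). \]
\end{itemize}
Moreover $\tR=R\otimes_{\C[\fa]^W}\C[\fa]$.
\end{lem}

\begin{proof}
Near a general point of the image of $D$ in $M$, choose analytic Darboux coordinates $(g,t,\dots)$ with $\pi=g^\epsilon$. Here $\epsilon$ is a positive integer, or possibly a half-integer if $Z$ is a mirror. Then $X_\pi=\epsilon g^{\epsilon-1}\partial_t$. If $\epsilon>1$, this derivation raises the order along $D$, which contradicts \eqref{flow}. So $\pi$ is a uniformiser along $D$. Either $\epsilon=1$ and $\tM\to M$ is unramified along $D$, or $\epsilon=\frac12$ and $s$ fixes $D$ pointwise.

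Put $\ell_D(\la)=\ord_Dy^\la$. The Poisson bivector near $D$ is $\partial_\pi\wedge X_\pi$ plus a regular bivector. So by \eqref{flow}, if two weight vectors are units along $D$, then the bracket of their logarithms, an element of $\cK$, lies in $\cD$. Apply this to $D$ and $D'$ and subtract. With $\ell=\ell_D-\ell_{D'}$, we find that $\ell(\la)\partial_\ka\pi-\ell(\ka)\partial_\la\pi$ vanishes on $Z$ for all $\la,\ka$. Since $Z$ is conical,
\begin{equation}\label{ell} \ell_D-\ell_{D'}\text{ vanishes on }Z. \end{equation}

If $D$ is unramified, the $X_p$ with $p$ linear are regular along $D$. So an element of $\cK[\Lambda]$ is regular along $D$ if and only if all its components are. This proves (a), with $n_Z=\max_D(-\ell_D)$.

Now let $Z$ be a mirror, and let $p\in\C[\fa]^W$ be the irreducible equation of its image. If no $D$ were ramified, the divisor of $p$ on $M=G\times^HV_M$ would be divisible by $2$. Then $p$ would be the square of a polynomial on $V_M$, which is invariant since $H$ is connected. This is absurd. So fix a ramified $D$, and normalise $\ell_D=0$. Then $s(y^\la)=c_\la y^{s\la}$ with $c_\la\in\cD^\times$, and \eqref{ell} gives $\ell_{sD'}=-\ell_{D'}$ for every $D'$. If $D'$ were unramified, regularity along $D'$ and $sD'$ would imply regularity along $D$, component by component. This is impossible for distinct divisors of a normal affine variety. So every $D'$ is ramified, and $\ell_{D'}=0$.

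It follows that $s$ is trivial on $\tR_Z/\pi$, and that $y^{\la-s\la}\equiv c_\la$ on every $D'$. Let $\phi$ be a monic lift of the least common multiple of the minimal polynomials over $\cD/\pi$ of the residues of $y^\delta$ on the various $D'$. Its reduction divides $x^2-c_\delta$, and it has degree one if $\delta\in(1-s)\Lambda$. Clearly $u\in\tR_Z$. The derivation $\pi X_\pi$ acts on the residue field of each $D'$. It kills $\cD/\pi$ and $y^\delta$, and it sends $u$ to the non-zero element $(\partial_\delta\pi)y^\delta\phi'(y^\delta)$. So the residue of $u$ is transcendental over the field generated by $\cD/\pi$ and $y^\delta$. Hence the elements $y^{i\delta}u^j$, which form a $\cK$-basis of $\cK[y^\delta]$, are independent modulo $\pi$. This gives the stated basis. The grading by $\Lambda/\Z\delta$ comes from the $X_p$ with $p$ linear and $s$-invariant, which are regular along each $D'$.

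Finally, we have shown that $M\to\fa/W$ is smooth in codimension one. So $M\times_{\fa/W}\fa$, which is Cohen--Macaulay, is normal.
\end{proof}

\subsection{Leading terms}
Put $s=1$ if $Z$ is not a mirror. The $\la$-components of the elements of $\tR_Z$ supported on the segment $[\la,s\la]$ form a lattice $\pi^{n_Z(\la)}\cD y^\la$. For a mirror, Lemma \ref{local} gives $n_Z(\la)=-|n|/k$, where $\la-s\la=n\delta$. Let $\Gamma_\la$ be the space of functions of weight $\la$ on $G\times^L\Sigma$ which lie in these lattices for all $Z$. By Lemma \ref{local},
\begin{equation}\label{vertex}
f_\la\in\Gamma_\la^{W_\la}\quad\text{if $f\in R$ and $\la$ is a vertex of the convex hull of its support.}
\end{equation}

The walls which are rational hyperplanes cut $\Lambda\otimes\mathbb R$ into open \emph{chambers}. A chamber $\cC$ determines a parabolic $P$, and each $n_Z$ agrees on $\overline\cC$ with an integral linear form. We may therefore rescale a trivialisation of $\Sigma$ by powers of the equations of the walls, so that
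\begin{equation}\label{gamma} \Gamma_\la=\Gamma(Y_P,\cL_\la)\qquad\text{for all }\la\in\overline\cC\cap\Lambda. \end{equation}
Let $z_\cC^\la$ $(\la\in\Lambda)$ be the units on $\Sigma$ which give this trivialisation. Being units, they are homogeneous. For $\la\in\overline\cC$, the highest weight vectors of weight $\la$ in $\Gamma_\la$ form a module $\C[\fa]\sigma_\la$, with $\sigma_\la|_\Sigma=z_\cC^\la$. Over $\cO$, the variety $Y_P$ and its line bundles depend only on $P\cap Z_G(Z)$. Consequently
\begin{equation}\label{sides} z_\cC^\la/z_{\cC'}^\la\text{ is a unit along $Z$, unless $Z$ is a rational hyperplane separating $\cC$ from $\cC'$.} \end{equation}

List the $W$-orbits in $\Lambda$ as $W\la_0,W\la_1,\dots$, in order of non-decreasing norm. Let $\Pi_i=\bigcup_{j\le i}W\la_j$, and let $R_i\subset R$ consist of the functions supported in $\Pi_i$. By \eqref{vertex}, taking the $\la_i$-component gives an injection
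\begin{equation}\label{gr} R_i/R_{i-1}\longrightarrow\Gamma_{\la_i}^{W_{\la_i}}. \end{equation}
We regard these modules as coherent sheaves on $Y/W$. The $R_i$ and $\Gamma_\la$ are reflexive, being defined by conditions along divisors.

\begin{lem}\label{codim1}
The map \eqref{gr} is surjective in codimension one. If $Z$ is a mirror, then every element of $\Gamma_\delta\otimes\cO$ is the $\delta$-component of an element of $\tR\otimes\cO$ supported on $\{0,\pm\delta\}$.
\end{lem}

\begin{proof}
Taking invariants is exact. So for the first statement it suffices to show that, for a mirror and $\la-s\la=n\delta$ with $n>0$, the $s$-invariant elements of $\tR_Z$ supported on $[s\la,\la]$ already give the lattice $\pi^{-n/k}\cD y^\la$. Let $g=y^{s\la}u^{n/k}$. Then $(g+sg)/2\equiv g$ modulo $\pi$, so its $\la$-component generates the lattice over $\cD$. The operator $\pi X_\pi$ commutes with $s$ and multiplies that component by a non-zero scalar times $\pi$. Since $\cD=\cD^s\oplus\pi\cD^s$, we obtain the whole lattice.

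For the second statement, let $E$ be the reflexive module of $s$-invariant elements of $\tR\otimes\cO$ supported on $\{0,\pm\delta\}$. The kernel of $E\to\Gamma_\delta\otimes\cO$ is the Cohen--Macaulay ring $(\C[Y]\otimes\cO)^s$. The cokernel is supported on a proper $G$-stable closed subset of the special fibre. Adjoint orbits have even dimension, so this subset has codimension at least $3$ in the total space. The second local cohomology of the kernel along it vanishes, and so the map is onto.
\end{proof}

\subsection{Large weights}
Fix $\cC$ and $P$. Let $\cB=\bigoplus\cB_\la$ be the image of $R^{L_0N}$ in $\C[\Sigma]$. It is a finitely generated algebra with $\cB_0=\C[\fa]^W$. Call $\nu\in\cC\cap\Lambda$ \emph{generic} if it lies in no proper subspace spanned by weights of a fixed finite set of generators. Let $Q$ be the monoid of elements of $\Lambda$ which are sums of positive roots, for a Borel subgroup contained in $P$. The form $(\nu,\cdot)$ is positive on $Q\smallsetminus\{0\}$.

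\begin{prop}\label{large}
Let $\nu$ be generic and $\ka\in\Lambda$. For $\la=\ka+n\nu$ with $n$ large, every element of $\Gamma_\la$ is the $\la$-component of an element of $R$ supported in $\la-Q$.
\end{prop}

\begin{proof}
Let $f\in R$ be a highest weight vector, non-zero on $\Sigma$, whose weight is a positive multiple of $\nu$. By the local structure theorem \cite[Theorem 2.3]{Kn1}, $M_f\cong N\times M'$ with $M'$ affine and $L$-stable. So the Hamiltonian reduction of $M_f$ by $N$ is smooth, affine and symplectic of dimension $2r$, and its ring is a quotient of $R[f^{-1}]^N$. The variety $\Sigma_f$ has dimension $2r$ and injects into this reduction. Hence $\Spec\cB[f^{-1}]$ is a component of the reduction.

Let $\cT\subset\Spec\cB$ be the union of these open sets. It is smooth, and $\Sigma\to\fa$ extends to a moment map $\cT\to\fa$ for $A$. As $\nu$ is generic, stabilisers in $A$ are finite. So this map is smooth, and its fibres are finite unions of orbits. The quotient $\cT/A=\mathrm{Proj}\bigoplus_n\cB_{n\nu}$ is projective over $\fa/W$. Thus $\cT/A\to\fa$ is finite and birational, hence an isomorphism. A stabiliser acts trivially on the tangent space, so it is trivial. Therefore $\cT$ is an $A$-torsor over $\fa$. Let the units $\tilde z^\la$ trivialise it. By Serre's theorem,
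\begin{equation}\label{serre} \cB_{\ka+n\nu}=\C[\fa]\,\tilde z^{\ka+n\nu}\qquad\text{for $n$ large}. \end{equation}

We claim that the linear form $j(\la)=\ord_Z(\tilde z^\la/z_\cC^\la)$ is zero for every wall $Z$. If $Z$ is not a mirror, let $\la\in\cC$. If it is, let $\la$ be in $\Lambda^s$ or equal to $\delta$, with $\delta$ on the same side as $\cC$. By Lemmas \ref{local} and \ref{codim1}, $\sigma_\la$ is the $\la$-component of some $g\in\tR\otimes\cO$ on whose support $(\nu,\cdot)\le(\nu,\la)$. We may take $g$ to be an $L$-eigenvector of weight $\la$. The elements of $U(\fn)\fn g$ obey the same bound on supports, but their $T$-weights exceed it, so they vanish on $\Sigma$. Thus $g$ is $N$-invariant on $N\Sigma$, and $g|_\Sigma$ extends to $\cT$ over $\cO$. By \eqref{sides}, this says that $j(\la)\le0$. So in both cases $j\le0$ on $\cC$. On the other hand, \eqref{vertex} and \eqref{serre} give $j(\ka+n\nu)\ge0$ for every $\ka$ and large $n$. The claim follows.

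So for $\la=\ka+n\nu$ with $n$ large, every element of $\C[\fa]\sigma_\la$ is the $\la$-component of a highest weight vector of weight $\la$ in $R$. Such a vector is supported in $\la-Q$, and so is everything it generates under $G$ and $\C[\g]$. Finally, $Y_P$ is closed in $G/\bar P\times\g\times\fa$ and $\cL_\nu$ is ample. So $\C[\g\times\fa]\otimes V(\la)\to\Gamma_\la$ is onto for large $n$.
\end{proof}

\subsection{Key argument}

\begin{prop}\label{onto}
The map \eqref{gr} is bijective for every $i$.
\end{prop}

\begin{proof}
Suppose that it is not onto for some $i$. Choose an open $\cU\subset Y/W$, with complement of codimension at least $2$, on which \eqref{gr} is onto for all indices up to $i$. Then $H^1(\cU,R_{i-1})\to H^1(\cU,R_i)$ is not injective. Let $j$ be minimal such that some non-zero $c\in H^1(\cU,R_j)$ dies in $H^1(\cU,R_i)$, and put $\tau=\la_j$. By minimality, the image $\bar c$ of $c$ in $H^1(\cU,\Gamma_\tau^{W_\tau})\subset H^1(\cU,\Gamma_\tau)$ is non-zero. We obtain a contradiction by multiplying $c$ into the range of large weights.

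Choose a chamber $\cC$ with $\tau\in\overline\cC$. Choose a generic $\nu\in\cC$ so close to the ray of $\tau$ that $\tau$ is the only maximum of $(\nu,\cdot)$ on $\Pi_j$. (If $\tau=0$, any generic $\nu$ will do.) Perturb $(\nu,\cdot)$ to a real linear form $\eta$ which is injective on $\Lambda$, has the same property, and is positive on $Q\smallsetminus\{0\}$. The set
\[ \Xi=\{\ka\in\Pi_i-Q:\ \eta(\ka)\ge\eta(\tau)\} \]
is finite. Take $n$ so large that $\ka+n\nu\in\cC$ and Proposition \ref{large} applies, for all $\ka\in\Xi\cup\{0\}$.

Consider the elements of $R$ supported in $n\nu+\Pi_i-Q$, and let $E$ be their image under projection to the components in $n\nu+\Xi$. Filter $E$ by $\eta$. By \eqref{vertex} and Proposition \ref{large}, the graded pieces are exactly the $\Gamma_{\ka+n\nu}$ with $\ka\in\Xi$, and the lowest one is the submodule $\Gamma_{\tau+n\nu}$. The quotient by it is reflexive. Hence $H^1(\cU,\Gamma_{\tau+n\nu})\to H^1(\cU,E)$ is injective.

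Lift $\bar f\in V(n\nu)\subset\Gamma_{n\nu}$ to $f\in R$ supported in $n\nu-Q$. Multiplication by $f$ gives a map $R_i\to E$, whose restriction to $R_j$ is
\[ R_j\longrightarrow\Gamma_\tau\xrightarrow{\ \bar f\ }\Gamma_{\tau+n\nu}\subset E. \]
Since $c$ dies in $H^1(\cU,R_i)$, we get $\bar f\bar c=0$ for all $\bar f\in V(n\nu)$.

But $V(n\nu)$ generates $\cL_{n\nu}$. So on $Y_P$ there is an exact sequence of vector bundles
\[ 0\to\cL_\tau\to V(n\nu)^*\otimes\cL_{\tau+n\nu}\to\mathcal V\to0. \]
It is exact on global sections, as $H^1(Y_P,\cL_\tau)=0$. The module $\Gamma(Y_P,\mathcal V)$ is reflexive, as $Y_P\to Y$ contracts no divisor. So $H^1(\cU,\Gamma_\tau)\to V(n\nu)^*\otimes H^1(\cU,\Gamma_{\tau+n\nu})$ is injective, and $\bar c=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectral}]
By Lemma \ref{local}(b), each reflection $s\in W_\la$ acts trivially on $\Gamma_\la/\pi$, where $\pi$ is the equation of its mirror. These reflections generate $W_\la$. So $W_\la$ acts trivially on the fibre $E_\la$ of the free $\C[\fa]$-module $\Gamma_\la$, and it fixes $\sigma_\la$. Thus $\Gamma_\la^{W_\la}$ has character $v^{\deg\sigma_\la}p_\la(v)\ch E_\la$. By Proposition \ref{onto}, $\sigma_\la$ lifts to a homogeneous highest weight vector $g_\la\in R$, and $g_\la|_\Sigma=z_\cC^\la$. Together with \eqref{vertex}, this shows that
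\begin{equation}\label{degree} d(\la)=\deg\sigma_\la=\deg z_\cC^\la\qquad(\la\in\overline\cC). \end{equation}
Now sum the characters of the $R_i/R_{i-1}$.
\end{proof}

\section{Degrees and colours}

\subsection{Wall-crossing}\label{wallsec}
We keep the notation of Section \ref{dual}. The product $b_\la=g_\la g_{-\la}|_\Sigma$ is a unit on $\fa^\circ$.

\begin{prop}\label{walls}
The function $d$ is $W$-invariant, and $d=\sum_Zm_Z|\theta_Z|$, where $Z$ runs over the walls which are rational hyperplanes. The integer $m_Z$ is given by $\ord_Zb_\la=m_Z|\theta_Z(\la)|$. Moreover:
\begin{itemize}
\item[(a)] If $Z$ is not a mirror, then $m_Z\ge0$. If in addition $Z$ is a root hyperplane of $G$, then $m_Z\ge1$.
\item[(b)] If $m_Z<0$, then $Z=\ker\beta^\vee$ for a root $\beta$ of $G$ lying in $\Lambda$, and $m_Z|\theta_Z|\ge-|\beta^\vee|$.
\end{itemize}
\end{prop}

\begin{proof}
The group $W$ permutes the $\Gamma_\la$, so $d$ is invariant. By \eqref{sides}, the order of $\sigma_\la|_\Sigma$ along $Z$, in a fixed trivialisation, is linear on each closed side of $Z$. So \eqref{degree} gives $d=\ell+\sum m_Z|\theta_Z|$, with $m_Z$ as stated and $\ell$ a real $W$-invariant linear form.

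To see that $\ell=0$, take a compact form of $G$ compatible with $H$ and $\iota$, and a compatible quaternionic structure on $S$. The conjugation of $G$, composed with the Weyl element of $\iota(\SL_2)$, fixes the $\mathfrak{sl}_2$-triple. These data therefore induce an antiholomorphic automorphism $c$ of the graded Hamiltonian space $M$. The invariants of degree $2$ on $M=G\times^HV_M$ are the Hamiltonians of the natural actions of $\mathfrak{sp}(S)^H$ and of the centraliser of $H\times\SL_2$ in $\h^\perp$. Those fixed by $c$ generate relatively compact groups, so by \eqref{flow} they are imaginary on $\Lambda$. Hence $c(\ell)=-\ell$. The cross-section $\Sigma$ is unique up to conjugacy. So, after composing with an element of $G$, the map $c$ induces an automorphism of $\Lambda$ which preserves $d$ and, by \eqref{flow}, negates $\ell$. As $\ell$ is the odd part of $d$, it is zero.

(a) Let $\la\in\cC$. By Lemma \ref{local}(a), $\sigma_\la\sigma_{-\la}$ is regular on $Y_P$ over $\cO$. Its restriction to the section $\xi\mapsto[1,\xi]$ is $b_\la$, so $m_Z\ge0$. Also, $\sigma_{-\la}$ is a section of $\cL_\la^{-1}$ over $\cO$. If $Z$ is a root hyperplane and $\xi\in Z$ is general, this section vanishes on the positive-dimensional flag variety $G_\xi/(\bar P\cap G_\xi)$ through $[1,\xi]$. So $m_Z\ge1$.

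(b) Let $G'$ be the connected centraliser of $L_0$. Its maximal torus is the connected centre of $L$, and its roots are roots of $G$ lying in $\Lambda$. The set $G'\Sigma$ is dense in a component $M'$ of $M^{L_0}$. By Luna's theorem that $M^{L_0}\git N_G(L_0)\to M\git G$ is finite \cite{Lu}, $M'$ maps onto $\fa/W$. So, after replacing $Z$ by a $W$-conjugate, there is a formal arc in $M'$ of the form $g\cdot x$, where $g$ and $x$ are Laurent points of $G'$ and $\Sigma$, and $\xi=\mu(x)$ is an arc through a general point of $Z$. By the Iwasawa decomposition, we may take $g$ in any given maximal unipotent subgroup of $G'$ normalised by the torus.

At most one pair of roots $\pm\beta$ of $G'$ vanishes on $Z$. Take $\beta$ simple, and write $g=g_0u_\beta(c)$, with $g_0$ in the product of the other positive root groups. Since $\mathrm{Ad}(g)\xi$ is integral, so are $c\,\beta^\vee(\xi)$ and $g_0$. Thus $x'=u_\beta(c)x$ is integral. If there is no such $\beta$, then $x$ is integral and $m_Z\ge0$. Otherwise take $\la$ with $\beta^\vee(\la)>0$. Then $g_\la(x)=g_\la(x')$ is integral, and $g_{-\la}(x)$ is a polynomial in $c$ of degree at most $\beta^\vee(\la)$ with integral coefficients. So $\ord_Zb_\la\ge-\beta^\vee(\la)$.
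\end{proof}

\subsection{Proof of Theorem \ref{main2}}\label{pol}
We restore the superscripts. Write $S^\vee=S^+\oplus S^-$ and $X=G^\vee\times^{H^\vee U^\vee}S^+$. This variety is quasi-affine, and the twist is trivial over its open Borel orbit. So Knop's theory \cite[Section 3]{Kn1} applies; see also \cite{Lo}. It gives the structure required in (D1), with $\Lambda$ the weight lattice of $X$, with $\Sigma$ lying over the open Borel orbit, and with $W$ the little Weyl group, defined by $M^\vee\git G^\vee=\fa/W$. That $H\times\SL_2\to G$ is the dual group of $X$ means for us that $X_*(T_H)$ and $W_H$ are this lattice and this group, that $\iota$ is principal in $L$, and that
\begin{equation}\label{norm} \text{a coroot of $H$ proportional to a coroot of $G$ is a coroot of $G$.} \end{equation}
The last condition comes from the normalisation of spherical roots in \cite{SV,KS}. So (D1) holds, and we must prove (D2).

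\emph{Step 1: the function $d$ on $\cC_X$.} Scaling $S^+$ is a Hamiltonian action on $M^\vee$. Its Hamiltonian is a $W$-invariant linear form $\epsilon$, which records the degree along $S^+$ of a function on $X$. For dominant $\la$, a copy of $V(\la)$ in $\C[M^\vee]$ is an $H^\vee$-equivariant polynomial map $V_{M^\vee}\to V(\la)^*$. Its degree minus its $\epsilon$-weight is at least $-\langle h^\vee,\la\rangle$. Equality holds exactly when the map factors through $S^+$ and has $U^\vee$-invariant values, that is, when the copy lies in $\C[X]$. Highest weight vectors in $\C[X]$ are non-zero on $\Sigma$. Hence
\begin{equation}\label{cone} d\ge\epsilon-h^\vee\text{ on dominant weights in $\Lambda$, with equality exactly on }\cC_X. \end{equation}
Since $\cC_X$ consists of dominant weights and $W$ acts through $W_G$, the cone lies in one closed Weyl chamber of $H$. For the corresponding positive roots $\alpha$, we have $\langle h^\vee,\alpha^\vee\rangle\ge0$.

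\emph{Step 2: an inequality at each wall.} Write $\Delta=\sum m^0_Z|\theta_Z|$. We claim that $m_Z\ge m_Z^0$ for all $Z$. If $Z$ is not conjugate to a facet, this is Proposition \ref{walls}, together with \eqref{norm} for mirrors. If $Z=\ker\alpha$ is a facet and a mirror, then \eqref{cone} and the invariance of $d$ under the reflection give $m_Z|\theta_Z|=-\frac12\langle h^\vee,\alpha^\vee\rangle|\alpha|$. By \eqref{colours}, this is $m_Z^0|\theta_Z|$. If $Z$ is a facet but not a mirror, we need $m_Z\ge1$. For a root hyperplane this is Proposition \ref{walls}(a). Otherwise there are dominant weights on both sides of the facet, so $d$ is not linear across it by \eqref{cone}, and $m_Z\ne0$.

Thus $d-\Delta$ is a non-negative combination of the $|\theta_Z|$. No $Z$ with $m_Z\neq0$ or $m_Z^0\ne0$ meets the interior of $\cC_X$, and we orient these $\theta_Z$ to be positive there. On $\cC_X$ the function $d-\Delta$ is a linear form $\sigma\ge0$. It suffices to show that $\sigma=0$.

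\emph{Step 3: $\sigma$ is $W$-invariant.} Let $\alpha$ be a simple root of $H$, with reflection $s$. Since $d-\Delta$ is convex and invariant, $\sigma(\alpha^\vee)\ge0$. If $\ker\alpha$ is a facet, then $d-\Delta$ is linear across it, and $\sigma(\alpha^\vee)=0$. Otherwise, consider $\sum m_Z^0\theta_Z(\alpha^\vee)$. The hyperplanes which do not separate $\cC_X$ from $s\cC_X$ contribute $0$ in total, as $s$ permutes their oriented equations. The only separating mirror is $\ker\alpha$, and it contributes at least $-2$. Each other separating hyperplane with $m_Z^0\ne0$ contributes at least $1$. There are at least two of these: some facet $Z$ separates the two cones, and so does $sZ\ne Z$. So the sum is non-negative, and $\sigma(\alpha^\vee)\le-\langle h^\vee,\alpha^\vee\rangle\le0$.

\emph{Step 4: $\sigma=0$.} Let $w_0$ be the longest element of $W$. We first note that $w_0h^\vee=-h^\vee$. Indeed, let $(e,h,f)$ now be the triple of $\iota^\vee$. Choose the Borel subgroup to contain the opposite of $U^\vee$ and to have an open orbit through the base point of $G^\vee/H^\vee U^\vee$, so that $h^\vee=-h$. The twisted covectors $f\pm h$ at that point, pulled back to $X$, lie in the closure of the Borel saturation of $\Sigma$ and have Cartan components $\pm h\in\fa$. They are conjugate under $\exp(\C e)$. So $-h^\vee\in Wh^\vee$, and $h^\vee$ is $W$-dominant.

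On $\cC_X$ we have $\sum m_Z^0\theta_Z=\epsilon-\sigma-h^\vee$. Averaging with the $w_0$-transform gives
\[ \epsilon-\sigma=\sum\nolimits'\theta_Z, \]
summed over the $Z$ with $m_Z^0\neq0$ for which $w_0\theta_Z$ is also positive on $\cC_X$. None of these is a mirror. Let $\la$ be a highest weight of $\C[X]$. If $\epsilon(\la)=0$, it follows that $\sigma(\la)=0$. Suppose that $\epsilon(\la)=1$ and $\sigma(\la)\ne0$. Then all the $\theta_Z$ in the sum vanish at $\la$. So $-w_0\la$ satisfies every facet inequality of $\cC_X$. This is impossible, since $\epsilon(-w_0\la)=-1$.

By Step 1, the derivation $X_\sigma$ preserves $\C[X]$, and it acts on $V(\la)\subset\C[X]$ by $\sigma(\la)$. So it kills the functions of degree at most $1$ along $S^+$. These generate the function field of $X$, whence $\sigma=0$. \qed

\section{Generalised Whittaker models}\label{examples}

In both families below, we identify the little Weyl group by its order, which is the product of the degrees of its basic invariants.

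\subsection{Hook type}
Let $G=\SO_{2k}$, $k=a+b$ with $a,b\ge1$, $H=\SO_{2b+1}$ and $S=0$, and let $\iota$ have partition $[2a-1,1^{2b+1}]$. Let $M^\vee$ be obtained by exchanging $a$ and $b$. The space $HU\backslash G$ is the one in \cite{GW2}, and \eqref{inj} holds in all odd residual characteristics. Here
\[ \Lambda=\Z^b,\qquad\cC_X=\{\la_1\ge\dots\ge\la_b\ge0\},\qquad h^\vee=(2b-2,\dots,2,0). \]
The space $V_{M^\vee}$ consists of the standard representation in degree $2b$ and trivial representations in degrees $4,8,\dots,4b-4$. Its basic invariants have degrees $4,8,\dots,4b$, so the little Weyl group is the full group of signed permutations. The non-zero weights of $V_M$ are the $\pm\la_i$, so \eqref{colours} holds, and \eqref{norm} is clear. Theorem \ref{main2} thus recovers the main theorem of \cite{GW2}.

\subsection{Minimal orbits}
Let $G$ be simply connected, of type $D_n$ $(n\ge4)$ or $E_n$. Let $\iota$ be the root $\SL_2$ of the branch node $\alpha_0$, let $H$ be its connected centraliser, and let $S=0$. Then $U$ is a Heisenberg group, and $\g_1$ is an irreducible symplectic representation of the simply connected group $H$. Each root $\SL_2$ of $H$ preserves a polarisation of $\g_1$. It follows that $M$ is split and unramified in all odd residual characteristics.

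Let $\iota^\vee$ have weighted Dynkin diagram $0$ on the subdiagram $D_4$ and $2$ elsewhere. Its centraliser contains $H^\vee=G_2$. With $S^\vee=0$, the space $V_{M^\vee}$ consists of two copies of the $7$-dimensional representation, in degrees $2i$ and $2j$, and of trivial representations in degrees $2l$:
\[
\begin{array}{c|c|c|c|c}
G&H&\iota^\vee&(i,j)&l\\\hline
D_n&A_1\times D_{n-2}&[2n-7,1^7]&(1,n-3)&2,4,\dots,2n-8\\
E_6&A_5&2A_2&(2,3)&2,3\\
E_7&D_6&A_5''&(3,5)&2,4,6\\
E_8&E_7&E_6&(5,9)&2,6,8,12
\end{array}
\]

\begin{thm}
The Plancherel density of the basic vector of $\mathrm{Ind}_{HU}^G\,\omega$ is the pushforward, under $t\mapsto t\,q^{-h^\vee/2}$, of the measure
\[ L(i,t,\mathrm{std})\,L(j,t,\mathrm{std})\prod_l\zeta_F(l)\ dt \]
on the compact group $G_2$.
\end{thm}

\begin{proof}
The highest weights of $\C[\mathrm{Spin}_8/G_2]$ are generated by the three outer fundamental weights. So $\cC_X$ is the face $\alpha_0=0$ of the dominant cone, and the weight lattice of $X$ is $X_*(T_H)$. The $G_2$-invariants of two vectors are generated by their three inner products. Hence the little Weyl group has degrees $2i$, $i+j$, $2j$ and the $l$, which are those of $W_H$. It lies in the group induced on $\fa$ by its stabiliser in $W_G$, which is $W_H$. So it equals $W_H$. The coroots of $H$ are coroots of $G$, which gives \eqref{norm}.

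The non-zero weights of $V_M=\g_1\oplus\g_2$ form a single $W$-orbit with multiplicity one. They are primitive, and they are not proportional to roots of $H$. They include the restrictions of the three simple roots adjacent to $\alpha_0$. The remaining facets of $\cC_X$ are mirrors with $\langle h^\vee,\alpha^\vee\rangle=2$. So $V_M$ is given by the colours of $X$, and Theorem \ref{main2} applies.
\end{proof}

\end{document}
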